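\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,microtype}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Bis}{\textsf{\textup{Bis}}}
\DeclareMathOperator{\Gr}{\textsf{\textup{Gr}}}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\newcommand*{\Cst}{\textup C^*}
\newcommand*{\Id}{\textup{Id}}
\newcommand*{\Cu}{\mathcal O}
\newcommand*{\Grd}{\mathcal G}
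\newcommand*{\GrdH}{\mathcal H}
\newcommand*{\Mult}{\mathcal M}
\newcommand*{\Comp}{\mathbb K}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\N}{\mathbb N}
\newcommand*{\T}{\mathbb T}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}

\begin{document}
\title[Classification of inverse semigroup actions]{Classification of outer inverse semigroup actions on nuclear \(\Cst\)-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify outer actions of countable inverse semigroups on separable \(\Cst\)-algebras with nuclear crossed product, up to tensoring with \(\Cu_\infty\otimes\Comp\). A complete invariant consists of the étale groupoid of germs on the primitive ideal space and the isomorphism class in equivariant E-theory. Neither the objects nor the arrows of this groupoid have to form a Hausdorff space. After tensoring with \(\Cu_2\otimes\Comp\), the groupoid alone determines the action, and proper algebraic morphisms of groupoids lift to essentially unique \(*\)-homomorphisms. We also show that every inverse semigroup action on the primitive ideal space of a separable nuclear \(\Cst\)-algebra occurs.
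\end{abstract}
\maketitle

\section{Introduction}

On topological spaces, inverse semigroups and étale groupoids describe the same symmetries, provided the groupoids are allowed to be non-Hausdorff (see~\cite{BEM}). On \(\Cst\)-algebras, they act by Hilbert bimodules, and these actions are the saturated Fell bundles over inverse semigroups (see \cite{BM,ExelCartan}). Such an action induces one on the primitive ideal space, whose groupoid of germs is called the \emph{dual groupoid}. We determine how much of the action this groupoid remembers.

More precisely, we consider actions of a countable inverse semigroup on separable \(\Cst\)-algebras, subject to two conditions. The crossed product should be nuclear. And the action should be \emph{outer}: each primitive ideal is the kernel of an irreducible representation that is fixed only by the trivial germ. Our main result is Theorem~\ref{the:main}. It says that two such actions with the same dual groupoid become isomorphic over this groupoid after tensoring with \(\Cu_\infty\otimes\Comp\) if and only if they are equivalent in equivariant E-theory. We assume no simplicity, no Hausdorff property, and no amenability or exactness of the dual groupoid.

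Tensoring with~\(\Cu_2\) removes the E-theory. The action may then be reconstructed from its dual groupoid (Theorem~\ref{the:O2}). The algebraic morphisms used in~\cite{BEM}, if proper, lift uniquely up to approximate unitary equivalence (Theorem~\ref{the:morphisms}). And all actions on primitive ideal spaces of separable nuclear \(\Cst\)-algebras are realised (Theorem~\ref{the:range}). So the correspondence between actions and groupoids in~\cite{BEM} extends from spaces to these \(\Cst\)-algebras.

If the dual groupoid has only identity arrows, our classification is that of Kirchberg \cite{Kirchberg,GabeO2,GabeOinf}, phrased with the E-theory of~\cite{DM}; for a single point it is the Kirchberg--Phillips Theorem~\cite{Phillips}. The closest earlier results concern groups. Gabe and Szabó~\cite{GS} classify amenable outer actions of countable groups on Kirchberg algebras by equivariant KK-theory. Pagliero and Szabó~\cite{PS} classify amenable, isometrically shift-absorbing, equivariantly \(\Cu_2\)-stable actions on non-simple nuclear \(\Cst\)-algebras, and Pagliero~\cite{Pagliero} finds the range of their invariant. These articles also treat locally compact groups, which we do not. Theorem~\ref{the:O2} is a \(\Cst\)-algebraic counterpart of the classification of regular subalgebras of the hyperfinite II\(_1\)~factor by measured groupoids in~\cite{PSV}.

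The proofs for a group~\(\Gamma\) rest on the Hilbert module \(\ell^2(\Gamma,B)\) and on a model action built from~\(\ell^2(\Gamma)\). Neither is available for non-Hausdorff groupoids. Indeed, there may be no conditional expectation from the crossed product onto the coefficient algebra (Example~\ref{exa:doubled}). We replace these tools by two approximation results, Theorem~\ref{the:domination} and Proposition~\ref{pro:expectation}. Both are obtained by letting the inverse semigroup act on the commutant of the coefficient algebra in a representation. The later sections combine them with methods from \cite{DL,GabeO2,GS,KP,Phillips}, which we credit where they are used.

\section{Outer gradings}

Throughout, \(S\) is a countable inverse semigroup with zero and unit, and \(E\subseteq S\) is its idempotent semilattice. Products of subspaces of a \(\Cst\)-algebra mean closed linear spans, and~\(\otimes\) is the minimal tensor product. We describe an action through the grading on its crossed product.

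\begin{definition}
An \emph{\(S\)-grading} on a \(\Cst\)-algebra~\(A\) is a family of closed subspaces \((A_s)_{s\in S}\) with dense linear span, such that \(A_0=0\), \(A_s^*=A_{s^*}\), \(A_sA_t\subseteq A_{st}\), and \(A_s\subseteq A_t\) for \(s\le t\). It is \emph{saturated} if \(A_sA_t=A_{st}\) for all \(s,t\). A linear map \(\varphi\colon A\to B\) is \emph{graded} if \(\varphi(A_s)\subseteq B_s\) for all~\(s\).
\end{definition}

The unit fibre~\(A_1\) contains an approximate unit for~\(A\), and \(A_e\) is an ideal in~\(A_1\) for \(e\in E\). If~\(Z\) is an ungraded \(\Cst\)-algebra, we grade \(Z\otimes A\) by the subspaces \(Z\otimes A_s\).

A saturated grading gives an action of~\(S\) on~\(A_1\) by the Hilbert bimodules~\(A_s\), and~\(A\) is a quotient of its full crossed product. The bimodules act on irreducible representations of~\(A_1\) by \(\theta\mapsto A_s\otimes_{A_1}\theta\), and hence on \(X\defeq\Prim A_1\). We write \(A_1(U)\) for the ideal of an open subset \(U\subseteq X\), and \(X_e\) for the domain of \(e\in E\). The \emph{dual groupoid}~\(\Grd\) consists of the germs \([s,p]\) of this action (see \cite[Section~3]{BEM}). We call~\(s\) \emph{trivial at~\(p\)} if \([s,p]\) is a unit, that is, if \(p\in X_e\) for some idempotent \(e\le s\).

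\begin{definition}
An irreducible representation~\(\theta\) of~\(A_1\) is \emph{free} if \(A_s\otimes_{A_1}\theta\cong\theta\) holds only when~\(s\) is trivial at \(\ker\theta\). A saturated grading is \emph{outer} if each primitive ideal of~\(A_1\) is the kernel of a free irreducible representation. A graded \(\Cst\)-algebra is \emph{admissible} if it is separable and nuclear and its grading is saturated and outer.
\end{definition}

\begin{example}
\label{exa:outer}
A saturated grading is outer if its dual groupoid has trivial isotropy groups. At the other extreme, let a countable group~\(\Gamma\) act on a simple separable \(\Cst\)-algebra, with all non-trivial elements acting by outer automorphisms. Then a free irreducible representation exists by \cite{Kishimoto,KMaperiodic}. So the grading of the crossed product by \(\Gamma\cup\{0\}\) is outer. Graded isomorphisms between crossed products for~\(\Gamma\) are the same as cocycle conjugacies.
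\end{example}

\begin{remark}
\label{rem:regrade}
A saturated grading extends to the inverse semigroup \(\Bis(\Grd)\) of open bisections of~\(\Grd\). For a bisection~\(t\), let~\(A_t\) be the closed span of all \(A_sA_1(U)\) with \(U\subseteq X_{s^*s}\) open and \([s,p]\in t\) for all \(p\in U\). Elements of~\(S\) with the same germ at~\(p\) give the same subspace \(A_sA_1(U)\) for small neighbourhoods~\(U\) of~\(p\). Hence \(A_tA_{t'}=A_{tt'}\), unions of bisections give closed sums, and the bisection of all germs of~\(s\) gives back~\(A_s\).

If~\(A\) is separable, we may therefore replace~\(S\) by any countable inverse subsemigroup of \(\Bis(\Grd)\) with zero and unit that is a basis for the topology. This changes neither~\(\Grd\) nor the action of germs on irreducible representations. So it preserves admissibility.
\end{remark}

\subsection{Regular representations}

We recall some results of~\cite{BEMreduced}. Let~\(A\) be saturated. Let \(I_s\subseteq A_1\cap A_s\) be the closed sum of the ideals~\(A_e\) for idempotent \(e\le s\), and let~\((u_i)\) be an approximate unit for it. Then \(A_sI_s=I_s\). For a representation~\(\rho\) of~\(A_1\), the strong limits
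\[
P_\rho(a)\defeq\lim\rho(au_i),\qquad a\in A_s,
\]
define a completely positive contraction from the full crossed product to \(\rho(A_1)''\). Its minimal Stinespring dilation is denoted \(\Ind\rho\). The \emph{reduced crossed product} is the completion for the supremum of the seminorms given by all \(\Ind\rho\). Irreducible representations~\(\rho\) already give this supremum.

The next lemma follows the idea of Archbold and Spielberg~\cite{AS}.

\begin{lemma}
\label{lem:descend}
If~\(A\) is outer, then \(P_\rho\) and \(\Ind\rho\) descend to~\(A\) for all~\(\rho\). If~\(A\) is admissible, then~\(A_1\) is nuclear.
\end{lemma}

\begin{proof}
Let~\(\theta\) be irreducible with kernel~\(p\). First we show that the seminorm given by \(\Ind\theta\) depends only on~\(p\). Since~\(\theta\) is cyclic, \(\lVert\Ind\theta(x)\rVert^2\le c\) holds if and only if \(P_\theta(y^*(c-x^*x)y)\ge0\) for all~\(y\); here \(x\) and~\(y\) are finite sums of homogeneous elements. Let \(w=\sum w_s\) be any such sum, and let~\(F\) be the set of those indices that are trivial at~\(p\). The other summands are killed by~\(P_\theta\). There is a single \(e\in E\) with \(p\in X_e\) and \(e\le s\) for all \(s\in F\). The restriction of~\(\theta\) to~\(A_e\) is nondegenerate. So \(P_\theta(w)\ge0\) if and only if \(\sum_{s\in F}b^*w_sb\in A_1\) is positive modulo~\(p\) for all \(b\in A_e\). This depends only on~\(p\).

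Hence it suffices to treat free~\(\theta\). Choose a representation~\(\tau\) of~\(A\) whose restriction to~\(A_1\) contains~\(\theta\) on a subspace~\(H_\theta\). The representation of~\(A_1\) on \(\tau(A_s)H_\theta\) is \(A_s\otimes_{A_1}\theta\), which is zero or irreducible. If~\(s\) is not trivial at~\(p\), this subspace is therefore orthogonal to~\(H_\theta\). If~\(s\) is trivial at~\(p\), then \(\tau(a)\xi=\lim\theta(au_i)\xi\) for \(a\in A_s\), \(\xi\in H_\theta\). Thus the compression of~\(\tau\) to~\(H_\theta\) is~\(P_\theta\), and \(\Ind\theta\) is contained in~\(\tau\).

For the universal representation~\(\rho\), the map~\(P_\rho\) factors the inclusion \(A_1\to A_1^{**}\) through~\(A\). If~\(A\) is nuclear, then so are this inclusion and~\(A_1\).
\end{proof}

\subsection{Adjoining a commutant}

Let~\(A\) be admissible and let~\(\rho\) be a representation of~\(A\) on a Hilbert space~\(H\). We call a \(\Cst\)-subalgebra \(N\subseteq\rho(A_1)'\) \emph{invariant} if \(\rho(A_s)N=N\rho(A_s)\) for all \(s\in S\). Then
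\[
D(\rho,N)\defeq\rho(A)N\subseteq\Bound(H)
\]
is a \(\Cst\)-algebra with a saturated grading by the subspaces \(\rho(A_s)N\).

We need the ideal structure of \(A_1\otimes N\) for separable~\(N\) (see \cite[Section~2]{BK}). Since~\(A_1\) is nuclear, the map \((\ker\theta,\ker\sigma)\mapsto\ker(\theta\otimes\sigma)\) is a well-defined homeomorphism \(\Prim A_1\times\Prim N\cong\Prim(A_1\otimes N)\). In particular, any ideal is the closed span of the elementary tensors in it.

\begin{lemma}
\label{lem:tensor}
If~\(N\) is separable and invariant, then \(D\defeq D(\rho,N)\) is outer. In particular, \(Z\otimes A\) is admissible if~\(Z\) is separable and nuclear.
\end{lemma}

\begin{proof}
The unit fibre~\(D_1\) is a quotient of \(A_1\otimes N\). So any primitive ideal of~\(D_1\) is the kernel of a representation \(\tau=\theta\otimes\sigma\) with free~\(\theta\). As a representation of~\(A_1\), \(D_s\otimes_{D_1}\tau\) is a multiple of \(A_s\otimes_{A_1}\theta\) because \(D_s=\rho(A_s)D_1\). If it is isomorphic to~\(\tau\), then \(A_s\otimes_{A_1}\theta\cong\theta\). Hence there is an idempotent \(e\le s\) with \(\theta(A_e)\ne0\), and then \(\tau(D_e)\neq0\).
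\end{proof}

\begin{proposition}
\label{pro:reduced}
If~\(N\) is separable, invariant and contains~\(1_H\), then \(D\defeq D(\rho,N)\) is the reduced crossed product for the action \((D_s)_{s\in S}\).
\end{proposition}

The proof adapts the argument of Anantharaman-Delaroche~\cite{AD} that nuclearity forces amenability. It contains a form of Fell absorption, compare~\cite{BussMartinez}.

\begin{proof}
The norm of~\(D\) dominates the reduced norm by Lemmas \ref{lem:descend} and~\ref{lem:tensor}. For the converse, we may restrict to a subspace and assume that~\(H\) is separable and~\(\rho\) nondegenerate.

Let \(L^\infty(\Omega)\) be the centre of \(M\defeq\rho(A_1)''\). It contains the projections~\(z_e\) onto \(\rho(A_e)H\) and the projections \(1_s\defeq\sup\{z_e:e\in E,\ e\le s\}\). The weak closure of \(\rho(A_s)\) is an equivalence bimodule between \(Mz_{ss^*}\) and \(Mz_{s^*s}\). So it induces a normal homomorphism \(\alpha_s\colon L^\infty(\Omega)\to L^\infty(\Omega)z_{ss^*}\) with \(xz=\alpha_s(z)x\) for \(x\in\rho(A_s)\), and hence for \(x\in D_s\). After removing a null set, the maps~\(\alpha_s\) come from an action of~\(S\) by non-singular partial Borel isomorphisms on the standard measure space~\(\Omega\). Let~\(\mathcal R\) be its measured groupoid of germs, with range map~\(r\).

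Let \(\ell^2(\mathcal R)\) be the Hilbert \(L^\infty(\Omega)\)-module of measurable functions on~\(\mathcal R\) with inner product \(\langle f,f'\rangle(\omega)=\sum_{r(g)=\omega}\overline{f(g)}f'(g)\). The semigroup~\(S\) acts on functions on~\(\mathcal R\) by left translation, extended by zero, and \(\langle sf,sf'\rangle=\alpha_s(\langle f,f'\rangle)\). Thus
\[
\lambda(x)(f\otimes\xi)\defeq sf\otimes x\xi,\qquad x\in D_s,
\]
represents the full crossed product of \((D_s)\) on \(\hat H\defeq\ell^2(\mathcal R)\otimes_{L^\infty(\Omega)}H\). With \(W_f\xi\defeq f\otimes\xi\), we get
\begin{equation}
\label{eq:coefficient}
W_f^*\lambda(x)W_f=\langle f,sf\rangle\,x\qquad\text{for }x\in D_s.
\end{equation}
Let~\(\delta\) be the characteristic function of the units. Then \(\langle\delta,s\delta\rangle=1_s\), and the vectors \(s\delta\otimes x\xi\) with \(x\in D_s\) are total. So~\(\lambda\) is induced from the identical representation of~\(D_1\). For the same reason, \(\lambda\rho=\Ind(\rho|_{A_1})\). This is a representation of the nuclear algebra~\(A\) by Lemma~\ref{lem:descend}. Hence there is a conditional expectation~\(\Phi\) from \(\Bound(\hat H)\) onto \(L\defeq\lambda\rho(A)''\).

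The normal map \(R\colon L\to M\), \(T\mapsto W_\delta^*TW_\delta\), is an \(M\)-bimodule map and satisfies
\[
R\bigl(\lambda\rho(a)^*\,T\,\lambda\rho(b)\bigr)=\rho(a)^*R(T)\rho(b)\qquad\text{for }a,b\in A_s.
\]
It suffices to check this for \(T\in\lambda\rho(A_t)\), where it follows from \(\alpha_{s^*}(1_t)=1_{s^*ts}\). Let \(F\in L^\infty(\mathcal R)\) act on~\(\hat H\) by multiplication. It commutes with \(\lambda\rho(A_1)\), so that \(m(F)\defeq R\Phi(F)\) lies in \(L^\infty(\Omega)\). The map~\(m\) is positive, unital and \(L^\infty(\Omega)\)-linear. Since \((sF)\lambda\rho(b)=\lambda\rho(b)F\) for \(b\in A_s\), we get
\[
\rho(a)^*m(sF)\rho(b)=\rho(a^*b)m(F)=\rho(a)^*\alpha_s(m(F))\rho(b)
\]
for all \(a,b\in A_s\). Thus \(m(sF)=\alpha_s(m(F))\), that is, \(m\)~is an invariant mean on~\(\mathcal R\).

By \cite[Section~3.2]{ADR}, an invariant mean yields a net \(f_i\in\ell^2(\mathcal R)\) with \(\langle f_i,f_i\rangle=1\) and \(\langle f_i,sf_i\rangle\to z_{ss^*}\) weakly for all~\(s\). By~\eqref{eq:coefficient}, the identical representation of~\(D\) is a pointwise weak limit of compressions of~\(\lambda\). So the reduced norm dominates the norm of~\(D\).
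\end{proof}

We will use the following consequence at the very end; see~\cite{KMideal} for related results.

\begin{corollary}
\label{cor:ideals}
An ideal~\(J\) in an admissible algebra~\(A\) is generated by \(J\cap A_1\).
\end{corollary}

\begin{proof}
Let~\(J'\) be the ideal generated by \(J\cap A_1\). The map \(A/J'\to A/J\) is isometric on the unit fibre, hence on all fibres. Both algebras are reduced crossed products by Proposition~\ref{pro:reduced} with \(N=\C\). So \(J'=J\).
\end{proof}

\section{Approximation by compressions}

Let \(\psi\colon A\to B\) be a graded \(*\)-homomorphism. In this section, a \emph{compression} of~\(\psi\) is a map
\[
a\mapsto\sum_{i=1}^n b_i^*\psi(a)b_i\qquad\text{with \(b_i\in B_1\) and }\Bigl\lVert\sum b_i^*b_i\Bigr\rVert\le1.
\]
The compressions form a convex set. We are going to find maps in its closure. The difficulty is that the~\(b_i\) must lie in the unit fibre, whereas the approximation is needed on all of~\(A\). The following lemma is a variant of a known approximation result for correspondences (compare~\cite{ADH}).

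\begin{lemma}
\label{lem:bimodule}
Let \(D\subseteq\Bound(H)\) be a \(\Cst\)-algebra and \(N\subseteq\Bound(H)\) a von Neumann algebra with \(ND\subseteq D\). Any completely positive contractive \(N\)-bimodule map \(T\colon D\to\Bound(H)\) is a pointwise weak limit of maps \(x\mapsto\sum_{i=1}^n b_i^*xb_i\) with \(b_i\in N'\) and \(\sum b_i^*b_i\le1\).
\end{lemma}

\begin{proof}
Passing to matrices over \(D\) and~\(N\), we see that it suffices to approximate the matrix coefficients of~\(T\) on vectors in~\(N\xi\) for a single \(\xi\in H\). The operators \((x+y)\oplus y\) with \(x\in D\), \(y\in N\) form a unital \(\Cst\)-algebra on \(H\oplus H\). On it, define
\[
\omega((x+y)\oplus y)\defeq\langle\xi,(T(x)+y)\xi\rangle.
\]
This functional is positive. Indeed, if~\((u_i)\) is an approximate unit for~\(D\), then
\[
T(x^*x+x^*y+y^*x)+y^*y\ge\lim T((x+y)^*u_i(x+y))\ge0.
\]
So~\(\omega\) is a weak\(^*\) limit of vector functionals~\(\omega_\zeta\) with~\(\zeta\) in a large multiple~\(K\) of \(H\oplus H\). The restrictions of \(\omega\) and~\(\omega_\zeta\) to~\(N\) are normal. Taking convex combinations, we make these restrictions converge in norm. The Powers--Størmer inequality in the standard form of~\(N\) now allows us to arrange \(\omega_\zeta|_N=\omega|_N\), by perturbations of~\(\zeta\) that tend to zero in norm.

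Then \(y\xi\mapsto y\zeta\) defines an \(N\)-linear partial isometry \(H\to K\). Let \(b_i\in N'\) be its components in the first summands of the copies of \(H\oplus H\). For \(x\in D\), \(y,y'\in N\), we have
\[
\sum_i\langle y\xi,b_i^*xb_iy'\xi\rangle=\omega_\zeta(y^*xy'\oplus0)\to\langle y\xi,T(x)y'\xi\rangle.
\]
Finally, pass to finite partial sums.
\end{proof}

\begin{theorem}
\label{the:domination}
Let~\(A\) be admissible and let~\(B\) be any graded \(\Cst\)-algebra. Let \(\varphi,\psi\colon A\to B\) be graded \(*\)-homomorphisms with \(\varphi(a)\in B_1\psi(a)B_1\) for all \(a\in A_1\). Then~\(\varphi\) is a pointwise norm limit of compressions of~\(\psi\).
\end{theorem}

\begin{proof}
Let~\(\pi\) be the universal representation of~\(B\), on~\(H\), and let \(N\defeq\pi(B_1)'\). For \(y\in N\), let \(\nu_s(y)\) act by \(1\otimes y\) on \(\pi(B_s)H\cong B_s\otimes_{B_1}H\) and by zero on the complement. This defines \(*\)-homomorphisms \(\nu_s\colon N\to N\) with
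\begin{equation}
\label{eq:nu}
\pi(b)y=\nu_s(y)\pi(b)\qquad\text{for }b\in B_s.
\end{equation}
The algebra~\(N\) is the directed union of its separable unital \(\Cst\)-subalgebras~\(N_0\) that are preserved by all~\(\nu_s\). Each~\(N_0\) is invariant for both \(\pi\psi\) and~\(\pi\varphi\). We claim that
\[
T\colon D(\pi\psi,N_0)\to D(\pi\varphi,N_0),\qquad\pi\psi(a)y\mapsto\pi\varphi(a)y,
\]
is a well-defined \(*\)-homomorphism.

Both unit fibres are quotients of \(A_1\otimes N_0\). If \(\pi\psi(a)y=0\) for \(a\in A_1\), \(y\in N_0\), then~\(y\) annihilates \(\pi(B_1\psi(a)B_1)\), so that \(\pi\varphi(a)y=0\). Since ideals are spanned by elementary tensors, \(T\) is well-defined on the unit fibre. It is well-defined and contractive on the other fibres because \(\lVert x\rVert^2=\lVert x^*x\rVert\). It preserves products and adjoints by~\eqref{eq:nu}. Thus~\(T\) is a surjective morphism of Fell bundles. Induced representations pull back to induced representations along such a morphism. So it extends to the reduced crossed products, and the claim follows from Proposition~\ref{pro:reduced}.

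Letting~\(N_0\) vary gives a \(*\)-homomorphism \(T\colon D(\pi\psi,N)\to\Bound(H)\) that is an \(N\)-bimodule map and satisfies \(T\pi\psi=\pi\varphi\). Now \(N'=\pi(B_1)''\). By Lemma~\ref{lem:bimodule} and Kaplansky's Density Theorem, \(\varphi\) is a pointwise weak limit of compressions of~\(\psi\). Convexity gives pointwise norm convergence.
\end{proof}

The same method yields our substitute for a conditional expectation.

\begin{proposition}
\label{pro:expectation}
Let~\(A\) be admissible. There are completely positive contractions \(T_n\colon A\to A\) with \(T_n(a)\to a\) for \(a\in A_1\) and \(\operatorname{dist}(T_n(a),I_s)\to0\) for \(a\in A_s\), \(s\in S\).
\end{proposition}

\begin{proof}
Take \(B=A\) and \(\psi=\Id\) above. By Lemmas \ref{lem:descend} and~\ref{lem:tensor}, applied to each~\(N_0\), the formula \(\pi(a)y\mapsto P_\pi(a)y\) defines a completely positive contractive \(N\)-bimodule map on \(D(\pi,N)\). So \(P_\pi\colon A\to A^{**}\) is a pointwise weak\(^*\) limit of compressions~\(T\) of the identity map. It fixes~\(A_1\) and maps \(A_s\) into~\(I_s^{**}\). Therefore, \(T(a)-a\to0\) weakly in~\(A\) for \(a\in A_1\), and \(T(a)\to0\) weakly in the Banach space \(A/I_s\) for \(a\in A_s\). Convex combinations give norm convergence, and separability gives a sequence.
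\end{proof}

\section{Existence and uniqueness of graded homomorphisms}
\label{sec:homs}

We fix an admissible algebra~\(A\) with dual groupoid~\(\Grd\) and \(X=\Prim A_1\). By Remark~\ref{rem:regrade}, we assume that \(S\subseteq\Bis(\Grd)\) is a basis. So~\(E\) is a basis of open subsets of~\(X\). We abbreviate \(\Cu\defeq\Cu_\infty\otimes\Comp\).

For open subsets, \(V\Subset U\) means that each open covering of~\(U\) has a finite subfamily that covers~\(V\). A continuous map is \emph{proper} if taking preimages preserves~\(\Subset\). Besides the Kirchberg--Phillips Theorem and the \(\Cu_2\)-Embedding Theorem \cite{KP,Phillips}, we use the following results for separable nuclear \(\Cst\)-algebras \(C\) and~\(C'\) without grading.
\begin{enumerate}
\item[(G1)] For any proper map \(\varrho\colon\Prim C'\to\Prim C\), there is a \(*\)-homomorphism \(\iota\colon C\to C'\otimes\Cu_2\otimes\Comp\) such that \(\iota(C(U))\) generates the ideal of \(\varrho^{-1}(U)\) for all open~\(U\). If \(C\) and~\(C'\) are stable and \(\Cu_2\)-stable, any homeomorphism \(\Prim C\cong\Prim C'\) lifts to an isomorphism. These are the two main theorems of~\cite{GabeO2}.
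\item[(G2)] Let~\(C'\) be unital. Any class in \(\mathrm{KK}(C,C')\) is represented by a \(*\)-homomorphism \(C\to C'\otimes\Cu\) that maps non-zero elements to full elements. It is unique up to asymptotic unitary equivalence. See \cite[Theorems A and~B]{GabeOinf}.
\end{enumerate}

\subsection{Full morphisms}

\begin{definition}
A \emph{source} is a graded algebra \(D=Z\otimes A\) with separable nuclear~\(Z\). For \(a\in D_1\), let \(U(a)\) be the smallest open subset \(U\subseteq X\) with \(a\in Z\otimes A_1(U)\); its ideal is generated by the slices of~\(a\).

A \emph{target} is a separable, saturated graded algebra of the form \(B=B'\otimes\Cu\), such that~\(B_1\) is nuclear and there is a proper map \(\varrho\colon\Prim B_1\to X\) for which~\(B_e\) is the ideal of \(\varrho^{-1}(e)\) for all \(e\in E\). We write \(B_1(U)\) for the ideal of \(\varrho^{-1}(U)\).
\end{definition}

The map~\(\varrho\) is the anchor map of the action on \(\Prim B_1\) in the sense of~\cite{BEM}. If~\(B\) is a target, then so are \(C([0,1])\otimes B\) and \(Y\otimes B\) for simple, separable, nuclear~\(Y\).

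Let \((B_s)_\infty\) be the image of \(\ell^\infty(\N,B_s)\) in \(\ell^\infty(\N,B)/c_0(\N,B)\). These subspaces span a graded \(\Cst\)-algebra~\(B_\infty\), which contains~\(B\) as the constant sequences. We use two standard forms of the diagonal sequence argument. Countably many norm conditions on a contraction in \((B_1)_\infty\) have a solution if any finitely many have approximate solutions. And a separable graded subalgebra of \((B_\infty)_\infty\) containing~\(B\) admits a graded \(*\)-homomorphism to~\(B_\infty\) that fixes~\(B\).

\begin{definition}
A \emph{morphism} from a source~\(D\) to a target~\(B\) is a graded \(*\)-homomorphism \(\varphi\colon D\to B_\infty\). It is \emph{full} if, for each \(a\in D_1\), the ideal in \((B_1)_\infty\) generated by~\(\varphi(a)\) contains \(B_1(U(a))\). We write \(\varphi\sim\psi\) if \(\varphi\) and~\(\psi\) are conjugate by a sequence of unitaries in \(\Mult(B_1)\).
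\end{definition}

Two Cuntz isometries in \(\Mult(\Comp)\) define a sum \(\varphi\oplus\psi\). It turns the equivalence classes of morphisms into a commutative monoid, with \(\varphi\oplus0\sim\varphi\). A sum is full if one summand is.

We have \(\varphi\sim\psi\) if and only if \(v^*\psi(\cdot)v=\varphi\) and \(v\varphi(\cdot)v^*=\psi\) for a contraction \(v\in(B_1)_\infty\). In one direction, multiply the unitary by a positive contraction in \((B_1)_\infty\) that acts as a unit on the images. In the other, the unitary \(2\times2\) dilation of~\(v\) gives \(\varphi\oplus0\sim\psi\oplus0\). Hence composition with a graded \(*\)-homomorphism between targets respects \(\sim\) and~\(\oplus\). Two such homomorphisms give equivalent composites if they are approximately unitarily equivalent by multipliers of the unit fibre: choose the \(n\)th unitary according to the \(n\)th entries of the sequences involved.

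For \(k\in\Z\), let \(\gamma_k\) be a non-zero endomorphism of~\(\Cu\) that multiplies \(\mathrm K_0(\Cu)\) by~\(k\), and let \(k\cdot\varphi\defeq(\Id_{B'}\otimes\gamma_k)\varphi\). The Kirchberg--Phillips Theorem gives
\begin{equation}
\label{eq:multiples}
1\cdot\varphi\sim\varphi,\qquad k\cdot\varphi\oplus l\cdot\varphi\sim(k+l)\cdot\varphi.
\end{equation}
We choose~\(\gamma_0\) to factor through \(\Cu\to\Cu\otimes\Cu_2\), \(x\mapsto x\otimes1\). If~\(\varphi\) is full, then so is \(k\cdot\varphi\), even for \(k=0\). Similarly, an embedding \(Y\otimes\Cu\to\Cu\) turns full morphisms to \(Y\otimes B\) into full morphisms to~\(B\), for~\(Y\) as above.

\begin{lemma}
\label{lem:full}
Let \(\varphi\) and~\(\psi\) be morphisms from~\(D\) to~\(B\), with~\(\psi\) full. For \(a\in D_1\), the element \(\varphi(a)\) lies in the ideal of \((B_1)_\infty\) generated by~\(\psi(a)\).
\end{lemma}

\begin{proof}
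We may assume \(a\ge0\). Let \(\delta>0\) and \(V\defeq U((a-\delta)_+)\). Then \(V\Subset U(a)\). Since~\(\varrho\) is proper, there are a positive \(b\in B_1(U(a))\) and \(\varepsilon>0\) such that \(B_1(V)\) is contained in the ideal generated by \((b-\varepsilon)_+\) (see \cite[Lemma~2.2]{GabeO2}). Since~\(\varphi\) is graded and~\(E\) is a basis, \(\varphi((a-\delta)_+)\) lifts to a bounded positive sequence~\((c_n)\) in \(B_1(V)\).

The algebra~\(B_1\) is \(\Cu_\infty\)-stable, hence purely infinite~\cite{KR}. So there are \(y_n\in B_1\) with \(y_n^*(b-\varepsilon)_+y_n-c_n\to0\). The elements \(x_n\defeq\max(b,\varepsilon)^{-1/2}(b-\varepsilon)_+^{1/2}y_n\) are bounded and satisfy \(x_n^*bx_n-c_n\to0\). Thus \(\varphi((a-\delta)_+)\) lies in the ideal generated by~\(b\), and hence in the one generated by~\(\psi(a)\).
\end{proof}

The next two proofs use the matrix trick and the reindexing argument of~\cite{GabeO2}.

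\begin{proposition}
\label{pro:unique}
If \(\varphi\) and~\(\psi\) are full morphisms from~\(D\) to~\(B\), then \(\varphi\otimes1\sim\psi\otimes1\) as morphisms to \(B\otimes\Cu_2\). In particular, \(0\cdot\varphi\sim0\cdot\psi\).
\end{proposition}

\begin{proof}
Write \(\varphi'=\varphi\otimes1\) and \(\psi'=\psi\otimes1\). Sources are admissible by Lemma~\ref{lem:tensor}. By Lemma~\ref{lem:full} and Theorem~\ref{the:domination}, \(\varphi\) is approximated by compressions \(\sum b_i^*\psi(\cdot)b_i\) with \(b_i\in(B_1)_\infty\). Let \(s_i\in\Cu_2\) be isometries with orthogonal ranges. The elements \(\sum b_i\otimes s_i\) and a diagonal argument give a contraction \(w\in(B_1\otimes\Cu_2)_\infty\) with \(w^*\psi'(\cdot)w=\varphi'\). Then
\[
\lvert\psi'(d)w-w\varphi'(d)\rvert^2=\varphi'(d)^*(w^*w-1)\varphi'(d)\le0.
\]
So \(\psi'(d)w=w\varphi'(d)\) and \(w^*w\varphi'(d)=\varphi'(d)\) for all \(d\in D\). The same holds with \(\varphi\) and~\(\psi\) exchanged.

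Consider the elements of \(\mathbb M_2((B_1\otimes\Cu_2)_\infty)\) that commute with the image of \(\diag(\varphi',\psi')\), and divide by those that annihilate it. Call this \(\Cst\)-algebra~\(F\). Let \(h\in(B_1)_\infty\) be a positive contraction that acts as a unit on \(\varphi(D)\) and~\(\psi(D)\). Then \(p=\diag(h\otimes1,0)\) and \(q=\diag(0,h\otimes1)\) are complementary projections in~\(F\). Each is subequivalent to the other by the first paragraph, so both are full. Their corners contain unital copies of~\(\Cu_2\), given by \(h\otimes\Cu_2\). So both are properly infinite and have trivial \(\mathrm K_0\)-class. Hence they are Murray--von Neumann equivalent~\cite{Cuntz}. The off-diagonal entry of a contractive lift of a partial isometry between them gives \(\varphi'\sim\psi'\).
\end{proof}

A map \(\eta\colon\N\to\N\) that tends to infinity induces a graded endomorphism~\(\eta^*\) of~\(B_\infty\). It fixes~\(B\) and hence preserves fullness.

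\begin{lemma}
\label{lem:reindex}
If \(\eta^*\varphi\sim\varphi\) for all such~\(\eta\), then~\(\varphi\) is equivalent to a graded \(*\)-homomorphism \(D\to B\).
\end{lemma}

\begin{proof}
Represent~\(\varphi\) by maps \(\varphi_n\colon D\to B\). Fix a finite subset of~\(D\) and \(\varepsilon>0\). For all sufficiently large~\(m\) and all \(n\ge m\), the maps \(\varphi_m\) and~\(\varphi_n\) are unitarily conjugate up to~\(\varepsilon\) on this subset. Otherwise, choosing a bad \(n=\eta(m)\) for each bad~\(m\) would contradict the assumption. Hence there are \(m_1<m_2<\dotsb\) and unitaries \(w_k\in\Mult(B_1)\) such that \(\Ad(w_k)\varphi_{m_k}(d)\) is a Cauchy sequence for~\(d\) in a dense subset of~\(D\). This sequence of maps defines a morphism with values in~\(B\) that is equivalent to~\(\varphi\). It is graded because \(B\cap(B_s)_\infty=B_s\).
\end{proof}

\subsection{An embedding theorem}

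\begin{theorem}
\label{the:exist}
For any source~\(D\) and target~\(B\), there is a full graded \(*\)-homomorphism \(D\to B\).
\end{theorem}

The passage through a suspension and a crossed product by~\(\Z\) comes from~\cite{KP} (see also \cite{GabeO2,GS}). What is new is the construction of an equivariant Hilbert module from Proposition~\ref{pro:expectation}.

\begin{proof}
It suffices to treat \(D=A\): tensor with an embedding \(Z\to\Cu_2\) to get the general case. By~(G1), there is a \(*\)-homomorphism \(\iota\colon A_1\to B_1\) such that \(\iota(A_1(U))\) generates \(B_1(U)\) for all~\(U\). In particular, \(\iota(A_e)\subseteq B_e\), so that \(\iota(I_s)\subseteq B_s\). The maps in Proposition~\ref{pro:expectation} define a map \(A\to(A_1)_\infty\) that sends \(A_s\) into~\((I_s)_\infty\). Composing it with~\(\iota\) gives a \emph{graded} completely positive contraction \(T\colon A\to B_\infty\) that extends~\(\iota\). Choose a separable graded subalgebra \(C\subseteq B_\infty\) with \(B_s\cup T(A_s)\subseteq C_s\subseteq(B_s)_\infty\).

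Let \(\mathcal F\defeq A\otimes_TC\) be the Stinespring module, with inner product \(\langle a\otimes c,a'\otimes c'\rangle=c^*T(a^*a')c'\). Let \(\mathcal F_1\) be the closed span of the vectors \(a\otimes c\) with \(a\in A_t\), \(c\in C_{t^*}\), \(t\in S\). Since~\(T\) is graded and \(tt^*suu^*\le s\) for all \(s,t,u\in S\), we get
\begin{equation}
\label{eq:module}
\langle\mathcal F_1,A_s\mathcal F_1\rangle\subseteq C_s.
\end{equation}
In particular, \(\mathcal F_1\) is a Hilbert \(C_1\)-module. If \(a\in A_t\), then \(T(a^*a)=\iota(a^*a)\in B_{t^*t}\). So \(a\otimes c=\lim a\otimes u_ic\) for \(c\in C\) and an approximate unit~\((u_i)\) of \(B_{t^*t}=B_{t^*}B_t\). This shows that \(\mathcal F=\mathcal F_1\otimes_{C_1}C\).

Kasparov's Stabilisation Theorem makes~\(\mathcal F_1\) a direct summand in \(\ell^2(\N,C_1)\). The left action on~\(\mathcal F\) becomes a \(*\)-homomorphism \(\Phi\colon A\to\Mult(C\otimes\Comp)\). It satisfies \(\Phi(A_s)(C_1\otimes\Comp)\subseteq C_s\otimes\Comp\) by~\eqref{eq:module}. Convex combinations of an approximate unit of \(C_1\otimes\Comp\) give an approximate unit \(h_n\in C_1\otimes\Comp\) for \(C\otimes\Comp\) that asymptotically commutes with~\(\Phi(A)\). Let \(k\in\Cu_2\) be positive with spectrum \([0,1]\). Then
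\[
\psi(f\otimes a)\defeq\bigl(f(h_n\otimes k)(\Phi(a)\otimes1)\bigr)_{n\in\N}
\]
defines a graded \(*\)-homomorphism \(C_0(0,1)\otimes A\to(C\otimes\Comp\otimes\Cu_2)_\infty\).

Let \(\kappa(f\otimes a)\defeq\iota(a)\otimes f(k)\) for \(a\in A_1\). View \(\xi=a\otimes b\in\mathcal F_1\) with \(a\in A_1\), \(b\in B_1\) as a column in \(C_1\otimes\Comp\). Since \(h_n\xi\to\xi\),
\[
\xi^*\psi(x)\xi=b^*\iota(a)^*\kappa(x)\iota(a)b\qquad\text{for }x\in C_0(0,1)\otimes A_1.
\]
Thus the ideal generated by~\(\psi(x)\) in the unit fibre contains~\(\kappa(x)\), which generates \(B_1(U(x))\otimes\Cu_2\). A diagonal argument and an embedding \(\Cu\otimes\Comp\otimes\Cu_2\to\Cu\) turn~\(\psi\) into a full morphism from \(C_0(0,1)\otimes A\) to~\(B\), which we again call~\(\psi\).

Identify \((0,1)\) with~\(\R\) and let~\(\tau\) be translation by~\(1\). By Proposition~\ref{pro:unique}, a unitary conjugates \(0\cdot\psi\) to \((0\cdot\psi)\tau\). This covariant pair extends \(0\cdot\psi\) to a morphism~\(\tilde\psi\) on \((C_0(\R)\rtimes\Z)\otimes A\). The algebra \(C_0(\R)\rtimes\Z\cong C(\T)\otimes\Comp\) contains a full projection~\(p\). The morphism \(\varphi(a)\defeq\tilde\psi(p\otimes a)\) is full because, for \(a\in A_1\), the ideal generated by \(p\otimes a\) contains \(C_0(\R)\otimes a\). Finally, Lemma~\ref{lem:reindex} applies to \(0\cdot\varphi\) by Proposition~\ref{pro:unique}.
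\end{proof}

\subsection{The group of morphisms}

Let \(\mathrm H(D,B)\) be the Grothendieck group of the monoid of equivalence classes of morphisms from~\(D\) to~\(B\). It is functorial for graded \(*\)-homomorphisms in both variables.

\begin{proposition}
\label{pro:group}
Each element of \(\mathrm H(D,B)\) is the class of a full morphism, which is unique up to equivalence. If~\(\alpha\) is a morphism from~\(D\) to \(C([0,1])\otimes B\), then its evaluations \(\alpha^0\) and~\(\alpha^1\) have the same class.
\end{proposition}

\begin{proof}
Let~\(\theta\) be full, as in Theorem~\ref{the:exist}. For full~\(\varphi\), Proposition~\ref{pro:unique} and~\eqref{eq:multiples} give \(\varphi\oplus0\cdot\theta\sim\varphi\) and \(\varphi\oplus(-1)\cdot\varphi\sim0\cdot\theta\). So the classes of full morphisms form a group. They also form an ideal in the monoid. Hence this group is the Grothendieck group.

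For homotopy invariance, we use a trick of Phillips~\cite{Phillips}. Adding~\(\theta\), we may assume~\(\alpha\) full. Let \(\beta\defeq(-1)\cdot\alpha\). Then \(\alpha\oplus\beta\sim0\cdot\theta\) as morphisms to \(C([0,1])\otimes B\). Choose representing maps \(\alpha_n^t\), \(\beta_n^t\) and a dense sequence~\((d_i)\) in~\(D\). For each~\(n\), choose \(0=t_0<\dots<t_{m(n)}=1\) such that \(\alpha^t_n(d_i)\) varies by less than~\(1/n\) on each subinterval for \(i\le n\). The maps
\[
\alpha_n^{t_0}\oplus\beta_n^{t_1}\oplus\alpha_n^{t_1}\oplus\dots\oplus\beta_n^{t_{m(n)}}\oplus\alpha_n^{t_{m(n)}}
\]
define a morphism. Let~\(\Theta\) be the morphism whose \(n\)th entry is the sum of \(m(n)\) copies of \(0\cdot\theta\). The equivalence \(\alpha\oplus\beta\sim0\cdot\theta\) holds uniformly in~\(t\). So pairing each~\(\beta_n^{t_j}\) with its right neighbour shows that our morphism is equivalent to \(\alpha^0\oplus\Theta\). Pairing it with its left neighbour gives \(\alpha^1\oplus\Theta\).
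\end{proof}

\section{Classification by E-theory}

E-theory only provides maps between suspensions. So we first show that a suspension in the source may be traded for a Kirchberg algebra.

\subsection{Removing the suspension}

Let~\(Q\) be the unital Kirchberg algebra in the bootstrap class with \(\mathrm K_0(Q)=0\) and \(\mathrm K_1(Q)=\Z\). A unitary that generates \(\mathrm K_1(Q)\) defines a unital \(*\)-homomorphism \(\bar\jmath\colon C(\T)\to Q\). View \(\T=\R/\Z\) and let~\(j\) be the restriction of~\(\bar\jmath\) to \(C_0(0,1)\). We often omit tensor factors~\(\Id\) from the notation.

\begin{proposition}
\label{pro:unsuspend}
For any target~\(B\), the map \(j^*\colon\mathrm H(Q\otimes A,B)\to\mathrm H(C_0(0,1)\otimes A,B)\) is bijective.
\end{proposition}

\begin{proof}
Let \(F(Z)\defeq\mathrm H(Z\otimes A,B)\). This contravariant functor is homotopy invariant by Proposition~\ref{pro:group}. Let \(r\colon F(C(\T))\to F(C_0(0,1))\) be restriction, and define \(\epsilon\colon C(\T)\to C(\T)\) by \(\epsilon(f)=f(0)1\).

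First we show that~\(r\) is surjective. The translation~\(\tau\) of \(C_0(\R)\) is homotopic to the identity. So any full morphism~\(\psi\) on \(C_0(\R)\otimes A\) satisfies \(\psi\tau\sim\psi\), and extends to \((C_0(\R)\rtimes\Z)\otimes A\). The inclusion \(C_0(0,1)\to C_0(\R)\) is a homotopy equivalence. Hence restriction along
\[
C_0(0,1)\to C_0(\R)\rtimes\Z\cong C(\T)\otimes\Comp
\]
is surjective on~\(F\). This homomorphism multiplies a function by a path of rank-one projections over \([0,1]\). It is homotopic to the one for a constant path, which factors through the inclusion into~\(C(\T)\).

Next we show that \(\ker r\) is the image of the idempotent map~\(\epsilon^*\), by a rotation argument in the spirit of~\cite{DL}. Clearly, \(r\epsilon^*=0\). Write an element of \(\ker r\) as \([\varphi]-[\psi]\) with full \(\varphi\) and~\(\psi\). Their restrictions to \(C_0(0,1)\otimes A\) are full and have the same class. So we may assume them to be equal. Let \(g\in C_0(0,1)\) be a positive contraction that is~\(1\) on \([1/3,2/3]\), and let~\((u_m)\) be an approximate unit for~\(A_1\). A diagonal argument for the elements \(\varphi(g\otimes u_m)=\psi(g\otimes u_m)\) gives a positive contraction \(h\in(B_1)_\infty\) with
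\[
h\varphi(x)=\varphi(x)h=\varphi(gx)=\psi(gx)=h\psi(x)=\psi(x)h
\]
for all \(x\in C(\T)\otimes A\). The unitary
\[
\begin{pmatrix}\sqrt{1-h^2}&-h\\h&\sqrt{1-h^2}\end{pmatrix}
\]
commutes with the image of \(\diag(\varphi\epsilon,\psi\epsilon)\). It conjugates \(\diag(\varphi(x),0)\) to \(\diag(0,\psi(x))\) for \(x\in C_0(1/3,2/3)\otimes A\). There is an endomorphism~\(c\) of~\(C(\T)\), homotopic to the identity, such that \(c-\epsilon\) has values in \(C_0(1/3,2/3)\). Then \(\varphi c\oplus\psi\epsilon\sim\varphi\epsilon\oplus\psi c\). Thus \([\varphi]-[\psi]=\epsilon^*([\varphi]-[\psi])\). It follows that~\(r\) restricts to a bijection on \(\ker\epsilon^*\).

Finally, we show that~\(F\) factors through KK on unital algebras. A \(*\)-homomorphism \(\kappa\colon Z\to Z'\otimes\Cu\) induces \(\kappa^*\colon F(Z')\to F(Z)\) by \(\varphi\mapsto(\varphi\otimes\Id_\Cu)\kappa\). Here we identify \(B\otimes\Cu\) with~\(B\) by an isomorphism \(\Cu\otimes\Cu\cong\Cu\) that preserves the generator of~\(\mathrm K_0\). Non-zero \(*\)-homomorphisms between tensor powers of~\(\Cu\) are determined by~\(\mathrm K_0\) up to approximate unitary equivalence. So this construction respects composition and extends the functoriality of~\(F\). The map~\(\kappa^*\) is additive in~\(\kappa\). By a diagonal argument, it depends only on the approximate unitary equivalence class of~\(\kappa\). Let~\(Z'\) be unital and let~\(\kappa_0\) represent the zero class as in~(G2). Then \(\kappa_0\oplus\kappa_0\) is equivalent to~\(\kappa_0\), so that \(\kappa_0^*=0\). Hence \(\kappa^*=(\kappa\oplus\kappa_0)^*\) depends only on the KK-class of~\(\kappa\), and all classes occur.

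In the category KK, the idempotent~\(\epsilon\) splits \(C(\T)\) as \(\C\oplus C_0(0,1)\). By the Universal Coefficient Theorem, \(\bar\jmath\) vanishes on the first summand and is invertible on the second. So~\(\bar\jmath^{\,*}\) is a bijection from \(F(Q)\) onto \(\ker\epsilon^*\), and \(j^*=r\bar\jmath^{\,*}\) is bijective.
\end{proof}

\subsection{The classification theorem}

Let \(A\) and~\(B\) be admissible algebras whose dual groupoids are identified with the same groupoid~\(\Grd\). We grade both by \(\Bis(\Grd)\) as in Remark~\ref{rem:regrade}. Let \(\Sigma A\defeq C_0(0,1)\otimes\Comp\otimes A\).

An asymptotic morphism \(\alpha_x\colon\Sigma A\to\Sigma B\), \(x\in[1,\infty)\), is \emph{graded} if the distance from \(\alpha_x(a)\) to \((\Sigma B)_t\) tends to zero for all \(a\in(\Sigma A)_t\) and all bisections~\(t\). It suffices to check this for~\(t\) in a countable basis. A homotopy is a graded asymptotic morphism to \(C([0,1])\otimes\Sigma B\). Recall from~\cite{CH} that the composite of two equicontinuous asymptotic morphisms is represented by \(\beta_{r(x)}\alpha_x\) for any sufficiently fast reparametrisation~\(r\). Gradedness only adds countably many conditions on~\(r\), as in~\cite{DM}. So graded asymptotic morphisms may be composed up to homotopy.

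\begin{definition}
We call \(A\) and~\(B\) \emph{E-equivalent over~\(\Grd\)} if there are graded asymptotic morphisms from \(\Sigma A\) to~\(\Sigma B\) and back whose composites are homotopic to the identity maps.
\end{definition}

\begin{theorem}
\label{the:main}
Let \(A\) and~\(B\) be admissible graded \(\Cst\)-algebras with dual groupoid~\(\Grd\). There is an isomorphism
\[
A\otimes\Cu_\infty\otimes\Comp\cong B\otimes\Cu_\infty\otimes\Comp
\]
of \(\Bis(\Grd)\)-graded \(\Cst\)-algebras if and only if \(A\) and~\(B\) are E-equivalent over~\(\Grd\).
\end{theorem}

\begin{proof}
The condition is necessary because \(\C\to\Cu_\infty\) is invertible in E-theory. For the converse, let \(S\subseteq\Bis(\Grd)\) be a countable basis as in Section~\ref{sec:homs}. Replace \(A\) and~\(B\) by \(A\otimes\Cu\) and \(B\otimes\Cu\). We get graded asymptotic morphisms~\(\alpha\) from \(C_0(0,1)\otimes A\) to \(C_0(0,1)\otimes B\) and~\(\beta\) in the opposite direction that are inverse up to homotopy. The algebras \(Q\otimes A\) and \(Q\otimes B\) are both sources and targets.

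The sequence \((j\alpha_n)_{n\in\N}\) is a morphism~\(j\alpha\) from \(C_0(0,1)\otimes A\) to \(Q\otimes B\). By Propositions \ref{pro:group} and~\ref{pro:unsuspend}, there is a full morphism~\(\varphi\) from \(Q\otimes A\) to \(Q\otimes B\) with \([\varphi j]=[j\alpha]\), and it is unique up to equivalence. Linear interpolation between \(n\) and~\(\eta(n)\) gives a homotopy from~\(j\alpha\) to \(\eta^*j\alpha\). So \(\eta^*\varphi\sim\varphi\) for all~\(\eta\). By Lemma~\ref{lem:reindex}, we may assume that~\(\varphi\) is a graded \(*\)-homomorphism \(Q\otimes A\to Q\otimes B\). Similarly, we get a full graded \(*\)-homomorphism \(\psi\colon Q\otimes B\to Q\otimes A\) with \([\psi j]=[j\beta]\).

Let \(\theta\colon C_0(0,1)\otimes B\to Q\otimes A\) be a full graded \(*\)-homomorphism. Then \(\psi j\oplus\theta\sim j\beta\oplus\theta\). That is, there are unitary multipliers~\(u_m\) of the unit fibre with
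\[
\bigl\lVert u_m(\psi j\oplus\theta)(y)u_m^*-(j\beta_m\oplus\theta)(y)\bigr\rVert\to0
\]
for all~\(y\). Let~\((d_i)\) be dense in \(C_0(0,1)\otimes A\). Choose~\(r\) with \(r(\N)\subseteq\N\), such that \(\beta_{r(x)}\alpha_x\) represents the composite~\(\beta\alpha\) and the norm above is less than~\(1/n\) for \(m=r(n)\) and \(y=\alpha_n(d_i)\), \(i\le n\). Then \(\psi j\alpha\oplus\theta\alpha\sim j\beta\alpha\oplus\theta\alpha\). Therefore,
\[
j^*[\psi\varphi]=[\psi j\alpha]=[j\beta\alpha]=[j]=j^*[\Id].
\]
Both \(\psi\varphi\) and~\(\Id\) are full. So \(\psi\varphi\sim\Id\) by Propositions \ref{pro:unsuspend} and~\ref{pro:group}. In the same way, \(\varphi\psi\sim\Id\).

For \(*\)-homomorphisms, \(\sim\) is approximate unitary equivalence by multipliers of the unit fibre, and it is compatible with composition. Elliott's intertwining argument gives an isomorphism \(Q\otimes A\to Q\otimes B\) that is a pointwise limit of such unitary conjugates of~\(\varphi\). Its inverse is a limit of conjugates of~\(\psi\). So both are graded. Now tensor with~\(Q\) once more and use \(Q\otimes Q\otimes\Cu\cong\Cu\).
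\end{proof}

\begin{remark}
The theorem is about isomorphism classes. We do not claim that the isomorphism constructed above represents the given class in E-theory.
\end{remark}

\section{Reconstructing actions from groupoids}

When does the dual groupoid suffice to recover an action, and which groupoids arise? The first question now has a short answer.

\begin{theorem}
\label{the:O2}
Let \(A\) and~\(B\) be admissible, graded by possibly different inverse semigroups. Any isomorphism~\(f\) between their dual groupoids lifts to an isomorphism \(A\otimes\Cu_2\otimes\Comp\cong B\otimes\Cu_2\otimes\Comp\) that maps \(A_t\otimes\Cu_2\otimes\Comp\) onto \(B_{f(t)}\otimes\Cu_2\otimes\Comp\) for each bisection~\(t\). In particular, the inclusions \(A_1\subseteq A\) and \(B_1\subseteq B\) become isomorphic after tensoring with \(\Cu_2\otimes\Comp\).
\end{theorem}

\begin{proof}
The identity map on~\(\Cu_2\) vanishes in E-theory. So the zero maps form an E-equivalence between \(A\otimes\Cu_2\) and \(B\otimes\Cu_2\) over the common dual groupoid. Apply Theorem~\ref{the:main} and \(\Cu_2\otimes\Cu_\infty\cong\Cu_2\).
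\end{proof}

Outerness cannot be dropped here: all actions of~\(\Z\) on~\(\Cu_2\) have the same dual groupoid and a nuclear crossed product.

An \emph{algebraic morphism} \(f\colon\Grd\curvearrowright\GrdH\) is a left action of~\(\Grd\) on the arrows of~\(\GrdH\) that commutes with right translations. By \cite[Section~4]{BEM}, it has an anchor map \(\varrho\colon\GrdH^{(0)}\to\Grd^{(0)}\) and induces a homomorphism \(f_*\colon\Bis(\Grd)\to\Bis(\GrdH)\). The latter preserves unions and satisfies \(f_*(U)=\varrho^{-1}(U)\) for open \(U\subseteq\Grd^{(0)}\). We call~\(f\) \emph{proper} if~\(\varrho\) is proper.

\begin{theorem}
\label{the:morphisms}
Let \(A\) and~\(B\) be admissible with dual groupoids \(\Grd\) and~\(\GrdH\), and let \(C\defeq B\otimes\Cu_2\otimes\Comp\). For any proper algebraic morphism \(f\colon\Grd\curvearrowright\GrdH\), there is a \(*\)-homomorphism \(\varphi\colon A\to C\) such that \(\varphi(A_t)\subseteq C_{f_*(t)}\) for all bisections~\(t\) and \(\varphi(A_U)\) generates the ideal \(C_{f_*(U)}\) of~\(C_1\) for all open \(U\subseteq\Grd^{(0)}\). It is unique up to approximate unitary equivalence by unitaries in \(\Mult(C_1)\).
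\end{theorem}

\begin{proof}
Choose a countable basis \(S\subseteq\Bis(\Grd)\) as in Section~\ref{sec:homs}. The subspaces \(C_{f_*(s)}\) for \(s\in S\) span a target with unit fibre~\(C_1\). The maps in question are the full graded \(*\)-homomorphisms to it. One exists by Theorem~\ref{the:exist}. Two of them become equivalent after tensoring with \(1\in\Cu_2\), by Proposition~\ref{pro:unique}. Now compose with an isomorphism \(\Cu_2\otimes\Cu_2\cong\Cu_2\) and use that unital endomorphisms of~\(\Cu_2\) are approximately inner.
\end{proof}

It remains to find the range of the invariant. Recall from~\cite{BEM} that actions of~\(S\) on topological spaces are equivalent to actions of its universal étale groupoid \(\Gr(S)\).

\begin{theorem}
\label{the:range}
The map \(A\mapsto\Prim A_1\) induces a bijection between
\begin{enumerate}
\item admissible \(S\)-graded \(\Cst\)-algebras, up to graded isomorphism after tensoring with \(\Cu_2\otimes\Comp\), and
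\item actions of \(\Gr(S)\) on primitive ideal spaces of separable nuclear \(\Cst\)-algebras, up to equivariant homeomorphism.
\end{enumerate}
\end{theorem}

\begin{proof}
The map is well-defined by Lemma~\ref{lem:descend} and injective by Theorem~\ref{the:O2}. Let~\(S\) act on \(X=\Prim C\) for a separable nuclear algebra~\(C\), with groupoid of germs~\(\Grd\). We may assume \(C\cong C\otimes\Cu_2\otimes\Comp\). By~(G1), each \(s\in S\) lifts to an isomorphism \(C(X_{s^*s})\to C(X_{ss^*})\). These generate a partial action of the free group~\(\Gamma\) on the set~\(S\), where a reduced word acts by the composite of its letters. Let \(\tilde\Grd\defeq\Gamma\ltimes X\). Evaluating words in~\(S\) gives a continuous surjective functor \(q\colon\tilde\Grd\to\Grd\) that is the identity on objects. Its kernel \(\mathcal N\defeq q^{-1}(X)\) is an open bundle of groups.

By~\cite{OS}, \(\Gamma\) has an outer action with Exel's approximation property on a simple, separable, nuclear \(\Cst\)-algebra~\(R\). Let \(D_1\defeq C\otimes R\), and let~\(A\) be the crossed product for the diagonal partial action of~\(\Gamma\) on~\(D_1\). Then \(\Prim D_1=X\), and~\(A\) has a saturated grading by subspaces~\(D_t\) for \(t\in\Bis(\tilde\Grd)\). This grading is outer: tensor irreducible representations of~\(C\) with a free one of~\(R\) (Example~\ref{exa:outer}).

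For \(s\in S\), let~\(A_s\) be the closed span of those~\(D_t\) for which \(q(t)\) consists of germs of~\(s\). Since~\(q\) is surjective and the identity on objects, taking preimages preserves products of bisections. So \((A_s)_{s\in S}\) is a saturated grading on~\(A\). Its unit fibre~\(A_1\) is spanned by the~\(D_t\) with \(t\subseteq\mathcal N\). Both \(A\) and~\(A_1\) are generated by Fell bundles over~\(\Gamma\) with unit fibre~\(D_1\). These bundles inherit the approximation property from~\(R\): tensor the approximating functions with an approximate unit of~\(C\). Hence \(A\) and~\(A_1\) are nuclear (see~\cite{ExelBook}).

Let \(p\in X\) and let~\(\theta\) be a free irreducible representation of~\(D_1\) with kernel~\(p\). The induced representation of~\(A\) acts on \(\bigoplus H_\gamma\), where~\(\gamma\) runs through the arrows of~\(\tilde\Grd\) with source~\(p\). The summands are pairwise inequivalent irreducible representations of~\(D_1\). For \(g\in\Grd\) with source~\(p\), let
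\[
K_g\defeq\bigoplus_{q(\gamma)=g}H_\gamma.
\]
The groupoid~\(\mathcal N\) permutes the summands of~\(K_g\) transitively. So the~\(K_g\) are pairwise inequivalent irreducible representations of~\(A_1\).

The kernel of~\(K_p\) intersects~\(D_1\) in~\(p\). Hence the map \(J\mapsto J\cap D_1\) from ideals of~\(A_1\) to ideals of~\(D_1\) is surjective. It is a lattice isomorphism by Corollary~\ref{cor:ideals}, applied to the grading of~\(A_1\) by a countable basis of bisections of~\(\mathcal N\). This identifies \(\Prim A_1\) with~\(X\), and \(A_sA_1(U)A_s^*=A_1(s\cdot U)\) for open \(U\subseteq X_{s^*s}\) by construction. So we get the given action on~\(X\). Finally, \(A_s\otimes_{A_1}K_p\cong K_{[s,p]}\) for \(p\in X_{s^*s}\). Thus~\(K_p\) is free, and~\(A\) is admissible.
\end{proof}

\begin{example}
\label{exa:doubled}
Let \(S=\{0,e,1,g\}\) with \(g^2=1\) and \(ge=eg=e^2=e\). Let it act on \(X=[0,1]\) by identity maps, with \(X_e=(0,1]\). The groupoid of germs is the interval with a doubled endpoint. By Theorem~\ref{the:range}, exactly one admissible algebra~\(A\) has this invariant, up to tensoring with \(\Cu_2\otimes\Comp\).

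It does not come from an action by partial automorphisms. Indeed, \(g\) would fix the essential ideal~\(A_e\) pointwise and hence act trivially, contradicting outerness at~\(0\). There is no conditional expectation \(P\colon A\to A_1\) either. For \(a\in A_g\) and \(b\in A_e\), we would have \(P(a)b=ab\), and hence \(P(a)^*P(a)=a^*a\). So~\(A_g\) would be isomorphic to the trivial Hilbert bimodule, again contradicting outerness.
\end{example}

\end{document}
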